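\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[totalwidth=155mm,totalheight=223mm,centering]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[Dynamic rays and order one half]{Dynamic rays of entire functions:\\ the threshold at order one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\rho>1/2$ we construct an entire function of order $\rho$ such that neither its Julia set nor its escaping set contains an arc. So Fatou's question of 1926 on escaping curves has a negative answer for functions of finite order, even under a regularity condition on the maximum modulus.

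In contrast, we prove that every entire function of order $\rho\in(0,1/2)$ satisfying the same regularity condition has dynamic rays, and that these are dense in the Julia set. No assumption on the singular values is needed.
\end{abstract}

\maketitle

\section{Introduction}

Fatou \cite{F} noticed that the Julia sets of some elementary entire functions contain curves on which the iterates tend to infinity, and he asked how general this phenomenon is. Eremenko \cite{E} later suggested that every point of the \emph{escaping set}
\[ I(f):=\{z\in\C: f^{\circ n}(z)\to\infty\} \]
might be joined to $\infty$ by a curve in $I(f)$. Such curves are now called \emph{dynamic rays}, and the combinatorial theory of entire functions is built on them.

Rottenfu{\ss}er, R\"uckert, Rempe and Schleicher \cite{RRRS} proved that every escaping point lies on such a curve under two hypotheses: $f$ has finite order, and $f$ belongs to the class $\mathcal B$ of functions with a bounded set of singular values. They showed that the first hypothesis cannot be omitted. The second is very restrictive; for instance, no function of order less than $1/2$ satisfies it. This leaves the question whether control of the growth alone produces rays. We show that it does below order $1/2$, and that it does not above.

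Let $M(r)=\max_{|z|=r}|f(z)|$. We say that $f$ has \emph{steady growth of order} $\rho\in(0,\infty)$ if
\begin{equation}\label{eq:steady}
 \log\log M(r)=\rho\log r+O\bigl((\log r)^{1/10}\bigr)\qquad(r\to\infty).
\end{equation}
This holds, with much room to spare, if $\log M(r)$ is comparable to $r^\rho(\log r)^a$ for some $a\in\R$.

\begin{thm}[Finite Order Without Curves]\label{thm:neg}
For every $\rho>1/2$ there is an entire function $f$ with steady growth of order $\rho$ such that $J(f)$ contains no arc. The Fatou set of $f$ is the basin of an attracting fixed point and contains all singular values. In particular, $I(f)$ contains no arc.
\end{thm}

\begin{remark}
Bergweiler and Rempe \cite[Question 7.8]{BR} ask whether, for $f$ of finite order, each escaping point can be joined to $\infty$ within $I(f)$. In our examples no escaping point can be joined to any other point.
\end{remark}

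As in \cite{RRRS}, a \emph{ray tail} is an injective curve $\gamma:[0,\infty)\to I(f)$ on which $f^{\circ n}\to\infty$ uniformly, and such that each of the curves $f^{\circ n}\circ\gamma$, $n\ge0$, tends to $\infty$.

\begin{thm}[Dynamic Rays Below Order $1/2$]\label{thm:pos}
Let $f$ be an entire function with steady growth of order $\rho<1/2$. Then $J(f)\cap I(f)$ contains a path-connected, forward invariant set on which $f^{\circ n}\to\infty$ uniformly. This set contains a ray tail, as well as closed curves surrounding any given bounded set. The union of the ray tails in $J(f)$ is dense in $J(f)$.
\end{thm}

Theorem \ref{thm:pos} applies, for example, to the Mittag-Leffler functions $E_\alpha$ with $\alpha>2$. It also applies to every product $\prod(1-z/a_n)$ with $|a_n|\asymp n^{1/\rho}$ and $\rho<1/2$, whatever the arguments of the $a_n$. Together, the two theorems decide whether steady growth forces the existence of rays for every order except $1/2$. We leave that order open, and also the case of irregular growth below it.

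\subsection*{Previous results}
For disjoint-type functions of finite order in $\mathcal B$, rays were also obtained by Bara\'nski \cite{Ba}. A function whose Julia set contains no arc is sketched in \cite[Theorem 8.4]{RRRS}. Further examples without rays are due to Bishop \cite{Bi}, Rempe \cite{R} and Brown \cite{Br}; Brown's examples come close to finite order. All of these lie in $\mathcal B$, so they must have infinite order. Mart\'i-Pete, Rempe and Waterman \cite{MRW} used approximation theory, without control of the growth, to show that $I(f)$ can have a one-point component.

For regularly growing functions of order less than $1/2$, Rippon and Stallard \cite{RS1,RS2} proved that $I(f)$ is connected and forms a ``spider's web''. The loops of this web are continua, and their argument does not produce arcs. As far as we know, Theorem \ref{thm:pos} is the first result that gives rays in the Julia set from a hypothesis on $M(r)$ alone.

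Two ideas in the proof of Theorem \ref{thm:neg} are borrowed. The use of folds that map over later folds, so that the oscillations of a curve multiply, comes from \cite[Section 6]{RRRS}. Our interpolation lemma is a relative of Bishop's folding \cite{Bi} and of the interpolations between power maps in \cite{KS,BL}.

The new point is that $f$ can be made almost constant, at a very large value, along a long folded corridor. This is impossible in $\mathcal B$. It allows the folds to be so short that they do not affect the order.

\subsection*{Structure of the article}
In Section \ref{sec:level} we select level curves and gradient lines of $\log|f|$ near which $f$ is expanding. In Section \ref{sec:rays} we assemble them into a graph, and prove Theorem \ref{thm:pos} by moving this graph into the Julia set. Section \ref{sec:counter} gives conditions under which a Julia set contains no arc. We construct a function in Section \ref{sec:constr} and verify the conditions in Section \ref{sec:prop}. An appendix contains two classical theorems and the interpolation lemma.

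\subsection*{Notation and basic definitions}
The right half-plane is $\HH$. The letters $c$ and $C$ denote positive constants that may change from line to line but do not depend on running indices. The \emph{cylinder metric} is $|dz|/|z|$. We often use Koebe's theorem in the following form: if $\psi$ is univalent and omits $0$ on a domain $U$, then
\begin{equation}\label{eq:koebe}
 |\psi'(w)/\psi(w)|\le 4/\dist(w,\partial U).
\end{equation}

\section{Level Curves and Gradient Lines}\label{sec:level}

In this section and the next, $f$ has steady growth of order $\rho<1/2$. We write $u=\log|f|$ and $\theta=1/10$. Lengths, distances, discs, areas and gradients refer to the cylinder metric, unless we specify the \emph{flat metric} $|f'/f|\,|dz|$.

A \emph{gradient line} is an arc on which $\arg f$ is constant and $u$ increases. The \emph{flux} of a subset of a level curve of $u$, or of the gradient lines starting there, is its flat length. Suppose that disjoint gradient lines of total flux $\Phi$ lie in a set of area $a$, and that $u$ increases by at most $\eta$ on each. The Cauchy--Schwarz inequality in the coordinate $\log f$ gives
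\begin{equation}\label{eq:LA}
 \text{mean length of the lines}\le (a\eta/\Phi)^{1/2}.
\end{equation}

For large $\sigma$, let $D_\sigma$ be the component of $\{u<\sigma\}$ containing $0$, and let $L_\sigma=\partial D_\sigma$.

\begin{lem}[Position of Level Curves]\label{lem:position}
We have $\log|z|=\rho^{-1}\log\sigma+O((\log\sigma)^\theta)$ on $L_\sigma$, and $D_\sigma$ is bounded.
\end{lem}
\begin{proof}
Put $t=\rho^{-1}\log\sigma$. The lower bound on $|z|$ follows from \eqref{eq:steady}. By \eqref{eq:steady} we can also fix $C_1$ with $\log M(\exp(t+C_1t^\theta))\ge2\sigma$. Suppose that $D_\sigma$ reaches $\log|z|=t+C_2t^\theta$, where $C_2>C_1$. Beurling's estimate (Theorem \ref{thm:beurling}) for $(u-\sigma)^+$ gives
\[ \sigma\le C\exp\bigl(-\tfrac12(C_2-C_1)t^\theta\bigr)\cdot\sigma\exp\bigl((\rho C_2+C)t^\theta\bigr). \]
Since $\rho<1/2$, this is false for a suitable $C_2$ and all large $t$.
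\end{proof}

So $D_\sigma$ is simply connected and $f$ maps it properly onto a disc. If $\sigma$ is a regular value of $u$, then $L_\sigma$ is an analytic Jordan curve around $0$. A gradient line starting on $L_\sigma$ reaches each higher level $\sigma'$ at a point of $L_{\sigma'}$.

Let $k$ be a large integer. The $1$-neighborhood of $\overline{D_{2^{k+3}}}\setminus D_{2^{k-1}}$ lies in an annulus
\[ Z_k=\bigl\{z:\bigl|\log|z|-\rho^{-1}k\log2\bigr|\le Ck^\theta\bigr\} \]
of area $a_k\asymp k^\theta$. On $Z_k$ we have $u\le2^{k+o(k)}$. By Jensen's formula, the number $\nu_k$ of zeros of $ff'$ inside the outer boundary of $Z_k$ is at most $2^{k+o(k)}$. We set
\[ \Lambda_k=2^{0.22k},\qquad \delta_k=2^{-k/100},\qquad \eps_k=2^{-k/1000},\qquad \Phi_k=2^k/(100a_k). \]

Our curves will have to avoid two kinds of obstacles. The first is the set
\[ \mathcal P=\{f(z): f'(z)=0,\ u(z)\text{ is large, and }z\in D_{3u(z)}\}. \]
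Its points in $Z_k$ come from critical points in $D_{Ck}$, so there are at most $k^2$ of them. The second kind consists of places where $f$ fails to expand.

\begin{defn}[Slow Arcs]
A simple arc avoiding the zeros of $f$ is \emph{$k$-slow} if it has diameter at least $\delta_k$, while its image under a continuous branch of $\log f$ has Euclidean diameter at most $\Lambda_k$.
\end{defn}

Note that a $k$-slow arc is also $(k+1)$-slow.

\begin{lem}[Passing Near a Point]\label{lem:near}
Let $B$ be a disc of radius $\eps_k$, and put $\eta_k=2^{k-k/3000}$. The levels $\sigma\in[2^k,2^{k+2}]$ for which $L_\sigma$ meets $B$ lie in an interval of length $\eta_k$. The gradient lines that start on a given $L_\sigma$, $\sigma\ge2^k$, and meet $B$ at a level at most $2^{k+2}$ have flux $O(\eta_k)$.
\end{lem}
\begin{proof}
Let $z\in L_\sigma\cap B$. Each circle of radius less than $1$ around $z$ meets $D_\sigma$. By Beurling's estimate,
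\[ u\le\sigma+C\sqrt{\eps_k}\,2^{k+o(k)}\le\sigma+\eta_k \]
on the doubled disc $2B$. This proves the first claim. It also shows that each of the gradient lines in question, when continued, crosses $2B\setminus B$ while $u$ increases by at most $\eta_k$. Now apply \eqref{eq:LA}.
\end{proof}

\begin{lem}[Good Level Curves]\label{lem:loops}
For large $k$ there is a regular value $\sigma_k\in[2^k,\frac32 2^k]$ such that
\begin{enumerate}
\item[(a)] each arc of length $1$ in $L_{\sigma_k}$ has flux at least $\Phi_k$;
\item[(b)] $\dist(L_{\sigma_k},\mathcal P)\ge\eps_k$;
\item[(c)] no $k$-slow arc meets $L_{\sigma}$ if $|\sigma-\sigma_k|\le10\Lambda_k$.
\end{enumerate}
\end{lem}
\begin{proof}
If (a) fails at a level $\sigma$, then $\int_{L_\sigma}|\nabla u|^{-1}\ge1/\Phi_k$ by Cauchy--Schwarz. By the coarea formula, these levels have measure at most $a_k\Phi_k=2^k/100$. By Lemma \ref{lem:near}, (b) fails on a set of measure $o(2^k)$.

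Write $\Lambda=\Lambda_k$. By averaging, we can choose $\sigma_k$ satisfying (a) and (b) such that the set
\[ S=\{z\in Z_k:|u(z)-\sigma_k|\le12\Lambda\} \]
has area $a\le C\Lambda a_k2^{-k}$ and contains $n\le C\Lambda\nu_k2^{-k}$ critical points, counted with multiplicity.

Suppose that a $k$-slow arc $\beta$ violates (c) at a point $z_0$, and let $w_0=\log f(z_0)$. For $\Lambda<r\le2\Lambda$, let $V_r$ be the component of
\[ \{(z,w):e^w=f(z),\ |w-w_0|<r\} \]
that contains $(z_0,w_0)$. The projection $z$ maps $V_r$ into $S$, is at most $\Lambda$-to-one, and covers $\beta$. The projection $w$ is a proper map onto a disc. By the Riemann--Hurwitz formula, its degree is at most $1+\Lambda n$.

The curves $z(\partial V_r)$ contain the boundary of a domain containing $\beta$, so their total length is at least $c\delta_k$. Integrating over $r$ and using Cauchy--Schwarz, we obtain
\[ (c\delta_k\Lambda)^2\le4\pi\Lambda^2(1+\Lambda n)\cdot\Lambda a. \]
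Hence $\delta_k^2\le\Lambda^42^{-k+o(k)}=2^{-0.12k+o(k)}$, which is false.
\end{proof}

\begin{lem}[Good Gradient Lines]\label{lem:lines}
Let $k$ be large and let $\alpha\subset L_{\sigma_k}$ be an arc of length $1$. Then there is a gradient line from $\alpha$ to $L_{\sigma_{k+1}}$ that has length $O(k^\theta)$, has distance at least $\eps_k$ from $\mathcal P$, and meets no $k$-slow arc.
\end{lem}
\begin{proof}
Write $\Lambda=\Lambda_k$. Parametrize a subarc of $\alpha$ by flux $y\in[0,\Phi_k]$, and let $g_y$ be the gradient line from the point $y$ to $L_{\sigma_{k+1}}$. We consider only $y\in[4\Lambda,\Phi_k-4\Lambda]$, and discard the finitely many $y$ for which $g_y$ or $g_{y\pm3\Lambda}$ meets a critical point.

By \eqref{eq:LA}, at least half of the lines have length $O(a_k)$. By Lemma \ref{lem:near}, the lines that pass too close to $\mathcal P$ have flux $o(\Phi_k)$. It remains to show the same for the lines that meet slow arcs. Choose a maximal $7\Lambda$-separated set $y_1,\dots,y_m$ of parameters of such lines, and slow arcs $\beta_i$ meeting $g_{y_i}$. Let $Q_i$ be the quadrilateral around $g_{y_i}$ bounded by $g_{y_i\pm3\Lambda}$ and the two level curves. Let $b_i$ be its area and $n_i$ the number of zeros of $f$ in it.

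\smallskip\noindent\emph{Claim.} The flat $\Lambda$-neighborhood of $\beta_i$ lies in $Q_i$.

\smallskip
Otherwise there is a simple arc from $g_{y_i}$ to $\partial Q_i$ on which $\log f$ has oscillation at most $2\Lambda$. By Lemma \ref{lem:loops}(c), this arc does not reach the levels $\sigma_k$ and $\sigma_{k+1}$. So a subarc crosses one half of $Q_i$, from $g_{y_i}$ to $g_{y_i\pm3\Lambda}$. Apply the argument principle to the region between this subarc and $\alpha$. It shows that $\arg f$ changes along the subarc by $3\Lambda$ plus $2\pi$ times the number of enclosed zeros. This contradiction proves the claim.

\smallskip
Again by the argument principle, each regular level set of $u$ between $\sigma_k$ and $\sigma_{k+1}$ has flux $6\Lambda+2\pi n_i$ in $Q_i$. So the neighborhood in the claim has flat area at most $4\Lambda(6\Lambda+2\pi n_i)$. For $0<r<\Lambda$, the set at flat distance $r$ from $\beta_i$ surrounds $\beta_i$ and thus has length at least $c\delta_k$. The coarea formula and Cauchy--Schwarz give $b_i(1+n_i)\ge c\delta_k^2$.

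As the $Q_i$ are disjoint, taking square roots and summing yields $m\delta_k\le C(a_k(m+\nu_k))^{1/2}$. Hence $m\le2^{0.51k+o(k)}$. The lines that meet slow arcs therefore have flux at most $14\Lambda m\le2^{0.73k+o(k)}=o(\Phi_k)$.
\end{proof}

\section{Functions With Dynamic Rays}\label{sec:rays}

Fix a large $k_0$. For $k\ge k_0$, choose gradient lines $e_k$ as in Lemma \ref{lem:lines}, in such a way that the end of $e_{k-1}$ and the start of $e_k$ lie on a common arc of length $1$ in $L_{\sigma_k}$. Put
\[ \Gamma=\bigcup_{k\ge k_0}(L_{\sigma_k}\cup e_k). \]
The lines $e_k$ and the short arcs between them form a curve to $\infty$, which we call the \emph{spine}. For $z\in\Gamma$, define $k(z)$ by $\sigma_{k(z)}\le u(z)<\sigma_{k(z)+1}$, and write $\delta(z)=\delta_{k(z)}$ and $\eps(z)=\eps_{k(z)}$. By construction, $z$ lies on no $k(z)$-slow arc, and $\dist(z,\mathcal P)\ge\eps(z)$.

\begin{prop}[The Graph is Almost Invariant]\label{prop:almost}
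There is a continuous map $h:\Gamma\to f^{-1}(\Gamma)$ with $\dist(h(z),z)\le\delta(z)$. The map $G=f\circ h:\Gamma\to\Gamma$ satisfies $k(G(z))\ge c2^{k(z)}$. On the disc of radius $\eps(G(z))$ around $G(z)$ there is a branch $\psi_z$ of $f^{-1}$ taking $G(z)$ to $h(z)$.
\end{prop}
\begin{proof}
The face $F_k$ of $\Gamma$ between $L_{\sigma_k}$ and $L_{\sigma_{k+1}}$ is simply connected and lies in $Z_k$. Let $k\ge2k_0$. The part of the spine with indices within $Ck^\theta$ of $k$ crosses $Z_k$, has length $O(k^{2\theta})$, and is disjoint from $F_k$. Hence $\log F_k$ has Euclidean diameter $O(k^{1/5})$.

Let $z\in\Gamma\setminus f^{-1}(\Gamma)$ and $k=k(z)$. Then $f(z)$ lies in a face whose index is comparable to $2^k$. On the component $U\ni z$ of the preimage of this face, $\log f$ has a branch with oscillation $O(2^{k/5})\le\Lambda_k$. Since $z$ lies on no $k$-slow arc, $U$ is contained in the $\delta_k$-disc around $z$.

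The domain $U$ is simply connected and bounded by a finite graph. Choose a Riemann map of $U$ whose center is not on $\Gamma$, and let $h$ be the radial projection of $\Gamma\cap U$ to $\partial U$. On $\Gamma\cap f^{-1}(\Gamma)$, let $h$ be the identity. The domains $U$ form a locally finite family, so $h$ is continuous by Carath\'eodory's theorem.

With $t=u(h(z))$, we have $|t-u(z)|\le\Lambda_k$ and $h(z)\in D_{2t}$. This gives the bound on $k(G(z))$. Any critical value of the proper map $f|_{D_{2t}}$ within distance $1$ of $G(z)$ belongs to $\mathcal P$. So $\psi_z$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Let $B(z)$ be the closed disc of radius $2\delta(z)$ around $z\in\Gamma$. By \eqref{eq:koebe}, $\psi_z$ is Lipschitz on $B(G(z))$ with constant $C/\eps(G(z))$. Since $k(G(z))\ge c2^{k(z)}$, it maps $B(G(z))$ into $B(z)$.

Write $z_n=G^{\circ n}(z)$ and $\kappa_n=k(z_n)$. The compact sets
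\[ B_n(z)=\psi_{z_0}\circ\dots\circ\psi_{z_{n-1}}(B(z_n)) \]
are nested. As $\kappa_1+\dots+\kappa_n\le2\kappa_n$, their diameters are at most
\[ 4\delta(z_n)\prod_{i=1}^nC/\eps(z_i)\le2^{-\kappa_n/200}. \]
The maps $z\mapsto\psi_{z_0}\circ\dots\circ\psi_{z_{n-1}}(z_n)$ are continuous, because the branches belonging to nearby points agree. They therefore converge uniformly to a continuous map $\Theta:\Gamma\to\C$ with
\[ \dist(\Theta(z),z)\le2\delta(z)\qquad\text{and}\qquad f\circ\Theta=\Theta\circ G. \]
So $\Theta(\Gamma)$ is path-connected and forward invariant, and $f^{\circ n}\to\infty$ uniformly on it. The curves $\Theta(L_{\sigma_k})$ wind around $0$ and tend to $\infty$. The image of the spine contains an injective curve to $\infty$, and this is a ray tail.

Next we show that $\Theta(z)\in J(f)$. Put $t=u(z_n)\asymp2^{\kappa_n}$ and $\Lambda=\Lambda_{\kappa_n}$. A gradient line of flat length $\Lambda$ starting at $z_n$ is not slow, so it lies in $B(z_n)$. Its image is a radial segment from modulus $e^t$ to modulus $e^{t+\Lambda}$. At the start of this segment, $u\le\exp(\rho t+Ct^\theta)$. By Lemma \ref{lem:position}, the segment contains a point with $u=\exp(\rho t+\rho\Lambda/2)$. The ratio of these two numbers tends to infinity with $n$.

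If $\Theta(z)$ were in the Fatou set, the functions $\log|f^{\circ(n+2)}|$ would be positive and harmonic on a fixed neighborhood of it for large $n$. Their values on $B_n(z)$ would then contradict Harnack's inequality.

Finally, the domains $D_\sigma$ exhaust the plane and $f$ is proper on each of them. So every path can be lifted from every preimage of its initial point. Lifts of ray tails are ray tails, and by Montel's theorem the iterated preimages of our ray tail are dense in $J(f)$.
\end{proof}

\begin{remark}
The assumption $\rho<1/2$ was used only in Lemma \ref{lem:position}. So the theorem holds for steady growth of any order whenever the conclusion of that lemma does.
\end{remark}

\section{Counterexamples}\label{sec:counter}

We first describe a pattern that is folded at all scales and in all positions. Then we list properties of an entire function that rule out arcs in its Julia set.

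The \emph{range} of a path $\gamma:[0,1]\to\C\setminus\{0\}$ is the interval of values of $\log|\gamma|$. A real function \emph{crosses} an interval $I$ at least $m$ times if there are $m$ non-overlapping parameter intervals, each having its endpoints mapped to the two endpoints of $I$. A path $\gamma$ crosses $I$ when $\log|\gamma|$ does.

We define \emph{walks} $\omega_n:[0,T_n]\to[0,2^n]$ from $0$ to $2^n$, made of steps $\pm1$ and interpolated linearly. The walk $\omega_0$ is a single step. Given $\omega_m$, put $L=2^m$ and obtain $\omega_{m+1}$ as follows. For $x=0,1,\dots,L$ in turn, run through $x+\omega_m$ forwards and backwards $L$ times. Then take a single step to $x+1$ if $x<L$, or run through $x+\omega_m$ once more if $x=L$. We have $T_{m+1}\le6\cdot4^mT_m$, so
\begin{equation}\label{eq:length}
 \log T_n=O(n^2).
\end{equation}

\begin{lem}[Folds Everywhere]\label{lem:walk}
Let $a<c<d<b$ be integers with $2(d-c)\le b-a-2$. If $\omega_n$ takes the values $a$ and $b$ on some parameter interval, then it crosses $[c,d]$ at least $d-c$ times there.
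\end{lem}
\begin{proof}
For $m<n$, the walk $\omega_n$ consists of \emph{$m$-blocks}, that is, forward or backward copies of $x+\omega_m$. We call $x$ the \emph{base} of the block. Consecutive $m$-blocks have opposite directions, are separated by at most one step, and have bases differing by at most $1$. This follows by downward induction on $m$, since a forward $(m+1)$-block with base $x$ begins and ends with forward $m$-blocks with bases $x$ and $x+2^m$. Moreover, each $m$-block belongs to a run of at least $2^{m+1}$ consecutive blocks with the same base.

Choose $L=2^m$ with $d-c\le L<2(d-c)$, and put $x=\min(c,b-L-1)$. Then $a<x<b-L$ and $[c,d]\subset[x,x+L]$. The parameter interval meets a block with base at most $a$ and a block with base at least $b-L$. So it contains a complete run with base $x$.
\end{proof}

Let $\Omega=\{z:|z|>1\}\setminus(-\infty,0]$.

\begin{thm}[No Arcs in the Julia Set]\label{thm:crit}
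Let $f$ be an entire function of finite order and let $\rho>0$. Let $\Sigma=\{z:|z|>2,\ |\arg z|<\theta_0\}$, where $\theta_0<\pi$, and let $K$ be the set of points whose orbits stay in $\Sigma$. Let $s_j\to\infty$ satisfy $s_j^{10}\le s_{j+1}\le s_j^{100}$, and let $j\mapsto j^+$ be a map of indices with $\log s_{j^+}\asymp s_j$. Say that a path with range $[a,b]$ \emph{spans} $j$ if $a\le s_{j-1}$ and $b\ge s_j^2$.

Suppose that the following hold, where $\gamma$ denotes any path in $K$, and $[a,b]$ and $[a',b']$ are the ranges of $\gamma$ and $f\circ\gamma$.
\begin{enumerate}
\item[(a)] We have $|f|<1/2$ outside $\Sigma$, and $f$ maps each component of $f^{-1}(\Omega)$ conformally onto $\Omega$.
\item[(b)] $b-a\le C\log(b'/a')+C(\log^+b')^{1/4}+C$.
\item[(c)] If $b-a\ge C$ and $b'-a'<\sqrt{b'}$, then $\bigl|\rho\log|\gamma|-x-\omega_n\circ p\bigr|\le C$ for some $n$, some $x\in\R$ and some continuous $p:[0,1]\to[0,T_n]$.
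\item[(d)] For large $j$ there are nondegenerate intervals $I_j\subset[s_{j^+}/2,s_{j^+}]$ with the following property. If $\gamma$ spans $j^+$, and $\beta$ is a subpath of $\gamma$ such that $f\circ\beta$ crosses $I_{j^+}$, then $\beta$ crosses $I_j$ at least three times.
\end{enumerate}
Then $J(f)=K$, and this set contains no arc. Its complement is the basin of an attracting fixed point and contains all singular values.
\end{thm}
\begin{proof}
By (a), $\C\setminus K$ is the basin of an attracting fixed point in the unit disc, and it contains the singular values. It suffices to show that $K$ contains no arc. For then $K$ has no interior, and so equals $J(f)$.

The inverse branches of $f$ on $\Omega$ take values in $\Sigma$. Every point of $\Sigma$ is at bounded hyperbolic distance in $\Omega$ from $\Omega\setminus\Sigma$. So these branches contract the hyperbolic metric of $\Omega$ by a fixed factor $\lambda<1$. For $z$ and $w$ in a connected subset of $K$, it follows that
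\begin{equation}\label{eq:contract}
 \dist_\Omega(z,w)\le C\lambda^k\Bigl(1+\bigl|\log|f^{\circ k}(z)|-\log|f^{\circ k}(w)|\bigr|\Bigr).
\end{equation}
Suppose that $\gamma$ is an arc in $K$, and let $[a_k,b_k]$ be the range of $\gamma_k=f^{\circ k}\circ\gamma$. By \eqref{eq:contract}, $b_k-a_k\to\infty$.

\smallskip\noindent\emph{Claim 1.} We have $b_k-a_k\ge\sqrt{b_k}$ for infinitely many $k$.

\smallskip
Otherwise (c) applies to $\gamma_k$ for all large $k$. Fix eight points on $\gamma$, and let $y_1<\dots<y_8$ be the values of $\log|f^{\circ k}|$ at these points. By \eqref{eq:contract}, all gaps $y_{i+1}-y_i$ tend to infinity with $k$. One of the five inner gaps $[y_i,y_{i+1}]$, $2\le i\le6$, has length at most $(b_k-a_k)/5$. Enlarge it by a constant to absorb the error in (c), and apply Lemma \ref{lem:walk}. We find that the number of times $\gamma_k$ crosses this gap tends to infinity with $k$.

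By \eqref{eq:contract}, each crossing corresponds to a subarc of $\gamma$ whose endpoints are within $O(\lambda^k)$ of two distinct points among the eight. This contradicts the uniform continuity of $\gamma$.

\smallskip\noindent\emph{Claim 2.} For large $k$, the path $\gamma_k$ spans an index that tends to infinity with $k$.

\smallskip
Since $f$ has finite order, every path in $K$ satisfies $\log a'\le Ca$ and $\log b'\le Cb$. So (b) shows that
\begin{equation}\label{eq:stretch}
 \log(b'/a')\ge c(b-a)\qquad\text{if $b$ is large and }b-a\ge\sqrt b.
\end{equation}
By Claim 1 and induction, $b_k\ge2a_k$ for all large $k$. Then
\[ \log(b_{k+1}/a_{k+1})\ge cb_k\ge c\log b_{k+1}, \]
so $a_k=o(b_k)$. Hence $\log a_{k+1}\le Ca_k=o(\log b_{k+1})$. If $j$ is maximal with $s_j^2\le b_k$, then $s_{j-1}\ge b_k^{1/20000}\ge a_k$ for large $k$. This proves the claim.

\smallskip
If a path in $K$ spans a large index $j$, then its image spans $j^+$. Indeed,
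\[ \log a'\le Cs_j^{1/10}\le\tfrac1{100}\log s_{j^+}\le\log s_{j^+-1}, \]
and $\log b'\ge cs_j^2\ge2\log s_{j^+}$ by \eqref{eq:stretch}.

So there are $k$ and large indices $j_0,j_1,\dots$, with $j_{i+1}=j_i^+$, such that $\gamma_{k+i}$ spans $j_i$. For $i\ge1$, let $m_i$ be the number of times that $\gamma_{k+i}$ crosses $I_{j_{i-1}}$. Then $1\le m_i<\infty$, and $m_i\ge3m_{i+1}$ by (d). This is impossible.
\end{proof}

\section{Entire Functions With Folded Strips}\label{sec:constr}

The function will be glued from infinitely many pieces of the form $\exp\circ A$, where $A$ maps a strip with a folded tentacle conformally onto a straight strip. We first study one such piece. The constants in Lemmas \ref{lem:inner} and \ref{lem:outer} are absolute.

\subsection*{A strip with a tentacle}
Let $t$ be large, and let $n$ be an integer with $2\le n\le2(\log t)^{1/3}$. Put
\[ X=e^t,\qquad N=\exp(t^{1/4}),\qquad \ell=2^n,\qquad R=Xe^{\ell+3},\qquad T=T_n. \]
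By \eqref{eq:length}, we have $\ell\le T=t^{o(1)}$.

In an auxiliary $(x,y)$-plane, draw for $k=1,\dots,T$ the horizontal segment at height $(k-1)/(2T)$ from $x=2+\omega_n(k-1)$ to $x=2+\omega_n(k)$. Join consecutive segments by vertical ones. This gives a simple polygonal arc $\Pi$.

The \emph{corridor} is the $1/(20T)$-neighborhood of $\Pi$ in the maximum norm. The \emph{neck} is the rectangle $\{-1<x\le2,\ |y|<\beta\}$, where $\beta\asymp1/t$ will be fixed below. Let $V$ be the union of the strip $\{0<\re\zeta<X\}$ with the images of the neck and the corridor under $\zeta=Xe^{x+iy}$. We round off all corners of $V$ at scale $\beta$ in the $(x,y)$-plane.

The part of $V$ in $\{\re\zeta\ge X\}$ is the \emph{tentacle}, and the point $\zeta=X$ is its \emph{mouth}. Put $O=\HH\setminus\overline V$, so that $O\supset\{\re\zeta>R\}$. The curve $\partial O$ is $C^1$, and each of its points lies on the boundary of a disc in $O$ of radius $r=c\beta X$. Let
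\[ A:V\to\{0<\re w<X\} \]
be a conformal isomorphism that fixes both ends of the strip.

\begin{lem}[The Inner Map]\label{lem:inner}
We can choose $\beta\asymp1/t$, translate $V$ vertically by $O(X)$, and normalize $A$ so that the following hold.
\begin{enumerate}
\item[(a)] $A(0)=0$ and $\frac12\min(\re\zeta,X/2)\le\re A(\zeta)\le\re\zeta$. In particular, $\frac12\le A'\le1$ on $i\R$.
\item[(b)] There are $x_1<x_2<x_3<x_4$ in $[X-N^3,X-N^2]$ with the following property. If $\re w=x_i$ and $|\im w|\le2N$, then $\log|A^{-1}(w)|$ equals $t+O(1)$ for odd $i$, and $t+\ell/2+O(1)$ for even $i$.
\end{enumerate}
\end{lem}
\begin{proof}
On the straight strip, $\re\zeta-\re A$ is bounded and harmonic. Its boundary values vanish except on an interval of length $O(\beta X)$ at the mouth, where they lie in $[0,X]$. So it is nonnegative, and at most $C\beta\re\zeta$ for $\re\zeta\le X/2$. With the maximum principle, this gives the inequalities in (a).

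Put $d=X-\re A$, which is $X$ times the harmonic measure of $i\R$ in $V$. Let $\zeta^*$ correspond to the final point of $\Pi$. Harnack's inequality along the neck and along $\Pi$, and the exponential decay of harmonic measure in the neck, give
\[ X\exp(-C/\beta-CT^2)\le d(\zeta^*)\le X\exp(-c/\beta). \]
By continuity, there is $\beta\asymp1/t$ with $d(\zeta^*)=N^2$. Normalize $A$ so that $A(\zeta^*)$ is real.

By reflection, $|A'|\le C$ on the part of the straight strip where $|\zeta-X|\ge X/4$. The semicircle $|\zeta-X|=X/4$ in the strip cuts off the tentacle, so $|A(\zeta^*)-A(0)|=O(X)$. Hence $|A^{-1}(0)|=O(X)$, and we translate this point to $0$. A point of the tentacle with coordinates $(x,y)$ still satisfies
\begin{equation}\label{eq:height}
 \log|\zeta|=t+x+O(1).
\end{equation}

The curve $A^{-1}([0,X-N^2])$ runs from $0$ through the whole corridor to $\zeta^*$. It meets the cross-section in the middle of the first segment of $\Pi$ at a point $A^{-1}(x_1)$. On this cross-section, $d$ is at most a constant times its value at the center, since $d$ is positive and vanishes on the two straight sides. By Harnack's inequality along $\Pi$, we get $X-x_1\le N^2e^{CT^2}\le N^3$.

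The walk $\omega_n$ goes on to visit $\ell/2$, $0$ and $\ell/2$, in this order. This yields $x_2,x_3,x_4$ and proves (b) for real $w$. The general case follows from \eqref{eq:koebe}.
\end{proof}

Let $Y$ be the domain to the right of the curve $\{\re A=X-N\}$. Thus $O\subset Y\subset\{\re\zeta>X-N\}$.

\begin{lem}[The Outer Map]\label{lem:outer}
There are a conformal isomorphism $H:Y\to\HH$ fixing $\infty$ and a number $\kappa\in(0,1)$, with $\log(1/\kappa)=O(T^2+\log t)$, such that
\begin{enumerate}
\item[(a)] $\re\zeta-R\le\re H(\zeta)\le\re\zeta$, and $|H^{-1}(w)-w|\le CR\log(|w|+2)$ for $\re w\ge1$;
\item[(b)] $\re H\ge\kappa X$ at all points of $O$ at distance at least $r$ from $\partial O$;
\item[(c)] $\kappa/5\le(H\circ A^{-1})'\le R/N$ on the line $\re w=X-N$.
\end{enumerate}
\end{lem}
\begin{proof}
Subtract from $\re\zeta$ the bounded harmonic function on $Y$ with the same boundary values. The result is positive and vanishes on $\partial Y$. So it is the real part of a conformal isomorphism $H:Y\to\HH$ fixing $\infty$. We normalize so that $H^{-1}(1)$ is real. The function $H^{-1}(w)-w$ has real part in $[0,R]$, so its derivative is $O(R/\re w)$. This proves (a).

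The same construction on $O$ gives a positive harmonic function $v$ that vanishes on $\partial O$ and satisfies $\re\zeta-R\le v\le\re H$. Any point as in (b) is joined to $\{\re\zeta\ge2R\}$ by a Harnack chain of $O(T^2+\log t)$ discs in $O$. Indeed, it takes $O(\ell+\log t)$ discs to move away from the boundary, and $O(T^2)$ discs to follow the outside of the corridor to its end. Hence $v\ge\kappa X$ at these points, for a suitable $\kappa$. This proves (b).

Now use the discs of radius $r$ that touch $\partial O$. Harnack's inequality in such a disc, and comparison with a logarithm in the annulus between the disc and its double, show that near $\partial O$
\[ v\ge\frac{\kappa X}{2r}\dist(\cdot,\partial O)\ \text{ in }O,\qquad d\le\frac{2X}{r}\dist(\cdot,\partial O)\ \text{ in }V. \]
So the function $\tilde v$ that equals $v$ on $\overline O$ and $-\kappa d/5$ on $V$ is subharmonic. The function $\tilde v+\kappa N/5-\re H$ is bounded above on $Y$ and vanishes on $\partial Y$. Therefore $\re H\ge\kappa(N-d)/5$ on $Y\cap V$. On this set we also have $\re H\le R(N-d)/N$, by the maximum principle. These two inequalities give (c).
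\end{proof}

\subsection*{The parameters}
Fix $\rho>1/2$ and a large number $s_0$, and put $P_0=1$ and $B_0=0$. Given $s_j$, $P_j$ and $B_j$, we apply the above with
\[ n_j=\lfloor(\log s_j)^{1/3}\rfloor,\qquad \ell_j=2^{n_j},\qquad t_j=\rho s_j+\log P_j-\ell_j/4, \]
and attach the index $j$ to all resulting objects. For $j=0$ we omit the tentacle, so that $A_0$ is the identity and $H_0$ is a translation. Then we set
\begin{gather*}
 \mu_j=1000/\kappa_j,\qquad q_j=\lceil2t_j\rceil,\qquad U_j=B_j+X_j-N_j,\\
 P_{j+1}=\mu_jP_j,\qquad B_{j+1}=U_j+q_j.
\end{gather*}
Let $U$ be the smallest of $U_0,\dots,U_j$ that exceeds $s_j$. Put $s_{j+1}=U$ if $U\le s_j^{100}$, and $s_{j+1}=s_j^{10}$ otherwise.

Inductively we have
\begin{equation}\label{eq:sizes}
 \log P_{j+1}\le s_j^{o(1)},\qquad t_j\sim\rho s_j,\qquad U_j\sim X_j,
\end{equation}
as well as $U_{j+1}\ge U_j^{10}$ and $U\ge s_j^{10}$. So $s_j^{10}\le s_{j+1}\le s_j^{100}$, and each $U_j$ is a member of the sequence $(s_i)$. We define $j^+$ by
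\[ s_{j^+}=U_j. \]
Thus the $j$-th tentacle will lie near $\log|z|=s_j$, and its deep part will be mapped to the moduli occupied by tentacle number $j^+$.

\subsection*{Gluing}
The Mittag-Leffler function $E_{1/\rho}$ equals $\rho\exp(z^\rho)+O(1)$ for $|\arg z|\le\pi/(2\rho)$ and is bounded elsewhere \cite{GO}. Let $f_0$ be a small positive multiple of it. Then $\T_0=\{|f_0|>1\}$ lies in this sector and outside the unit disc, and
\[ \zeta_0=\log f_0=z^\rho+O(1) \]
maps $\T_0$ conformally onto $\HH$. Define nested domains $\T_j$ and conformal isomorphisms $\zeta_j:\T_j\to\HH$ by
\[ \T_{j+1}=\zeta_j^{-1}(Y_j),\qquad \zeta_{j+1}=\mu_jH_j\circ\zeta_j. \]
Lemma \ref{lem:outer}(a) gives $\re\zeta_j\le P_j\re\zeta_0$. Consequently,
\begin{equation}\label{eq:far}
 \log|z|\ge s_j/2\quad\text{on }\T_{j+1}.
\end{equation}

Near $\partial\T_{j+1}$ we use the coordinate $w=A_j(\zeta_j)-(X_j-N_j)$. For $0\le\re w<N_j$ we have $\re\zeta_{j+1}\le\mu_jR_j<X_{j+1}/2$. So we can write $A_{j+1}(\zeta_{j+1})=\tau_j(w)$ there. By reflection, $\tau_j$ is univalent on $\{|\re w|<N_j\}$. By Lemmas \ref{lem:inner}(a) and \ref{lem:outer}(c),
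\begin{equation}\label{eq:tau}
 100\le\tau_j'\le\mu_jR_j/N_j\le2^{q_j-3}\quad\text{on }i\R.
\end{equation}
Let $\mathcal E_j$ be the map that Lemma \ref{lem:interp} provides for $\tau_j$.

We call $\{0\le\re w\le2q_j\}$ the \emph{$j$-th layer}. The \emph{$j$-th band} is what remains of $\T_j\setminus\T_{j+1}$ when the $(j-1)$-th layer is removed. Define
\[ g=\begin{cases} f_0&\text{outside }\T_0,\\ \exp(B_j+A_j(\zeta_j))&\text{on the $j$-th band},\\ e^{U_j}\mathcal E_j(w)&\text{on the $j$-th layer}.\end{cases} \]
These definitions agree on common boundaries. So $g:\C\to\C$ is quasiregular, and holomorphic outside the layers.

We call $\log|g|$ the \emph{level}, and the components of $g^{-1}(\Omega)$ the \emph{tubes}. By Lemma \ref{lem:interp}(c), each tube begins either on $\partial\T_0$ or with an initial piece in some layer. It then passes once through each later band and layer. In the $j$-th band it has the form $\{|\im A_j-2\pi m|<\pi\}$ for an integer $m$. Each tube is mapped homeomorphically onto $\Omega$.

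\subsection*{Straightening}
The function $\log z$ is univalent in the coordinate $w$ for $|\re w|<N_j$. By Koebe's distortion theorem, the cylinder area of the $j$-th layer is at most $Cq_j/N_j$ times that of $\{|\re w|<N_j/2\}$. The latter set lies in $\{z\in\T_0:\re\zeta_0\le2R_j\}$, which has cylinder area $O(t_j)$. So the layers have finite total area.

By the measurable Riemann mapping theorem and Theorem \ref{thm:twb}, there is a quasiconformal map $\varphi:\C\to\C$ such that $g\circ\varphi^{-1}$ is entire, $\varphi(0)=0$, and $\varphi(z)/z\to1$ as $z\to\infty$. Fix $\theta_0\in(\pi/(2\rho),\pi)$. Then $g\circ\varphi^{-1}$ is bounded outside the corresponding set $\Sigma$. For small $\eps>0$, the entire function
\[ f=\eps\cdot g\circ\varphi^{-1} \]
therefore satisfies condition (a) of Theorem \ref{thm:crit}. Passing from $g$ to $f$ changes both $\log|z|$ (on $\T_0$) and the level by $O(1)$.

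\section{Properties of the Counterexample}\label{sec:prop}

It remains to determine the growth of $f$ and to verify conditions (b), (c) and (d).

\begin{lem}[Comparison of Coordinates]\label{lem:coord}
If $j\ge1$ and $\re\zeta_j\ge\mu_{j-1}$, then
\[ |\zeta_0-\zeta_j/P_j|\le\tfrac12|\zeta_j|/P_j+2R_{j-1}t_{j-1}^2. \]
In particular, $\rho\log|z|=\log|\zeta_j|-\log P_j+O(1)$ if $\re\zeta_j\ge X_j/2$.
\end{lem}
\begin{proof}
Put $\eta_i=\zeta_i/P_i$. For $i<j$, Lemma \ref{lem:outer}(a) gives
\[ |\eta_i-\eta_{i+1}|\le CR_i\log(|\eta_{i+1}|+2)\le R_it_i^2+|\eta_{i+1}|/t_i. \]
Since $\sum1/t_i$ is small and the $R_i$ increase rapidly, the claim follows.
\end{proof}

\begin{prop}[Order of Growth]\label{prop:growth}
For every $\alpha>0$ we have $\log\log M(r)=\rho\log r+O((\log r)^\alpha)$.
\end{prop}
\begin{proof}
On $\T_j\setminus\T_{j+1}$, Lemmas \ref{lem:inner}(a) and \ref{lem:interp}(b) give
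\[ \log|g|\le B_j+\re\zeta_j\le CP_j\re\zeta_0; \]
here we used $B_j\le4\re\zeta_{j-1}$. By \eqref{eq:sizes} and \eqref{eq:far}, we have $\log P_j=O((\log|z|)^\alpha)$ on this set. This proves the upper bound.

For $x\in[\mu_{j-1}R_{j-1}t_{j-1}^2,X_j/2]$, the point with $\zeta_j=x$ lies in the $j$-th band. It satisfies $\log|g|\ge x/2$, and $|\zeta_0|\le4x$ by Lemma \ref{lem:coord}. The gap between this interval of values $x$ and the next one has logarithmic length at most $t_j^{o(1)}$. As $M(r)$ is increasing, the lower bound follows.
\end{proof}

The \emph{spread} of a set is the oscillation of $\log|z|$ on it. Put
\[ \Delta_j=X_j\exp(-t_j^{1/5}),\qquad \mathcal U=\{0,U_0,U_1,\dots\}. \]
By \eqref{eq:tau}, the levels in the $j$-th layer are less than $U_j+\Delta_j/2$. Outside the initial pieces of tubes, they are at least $U_j$. Initial pieces have spread $O(1)$, by \eqref{eq:koebe}.

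\begin{lem}[Tubes are Slow Only in Tentacles]\label{lem:slow}
Let $S$ be the part of a tube with levels in $[a,b]\subset[1,\infty)$.
\begin{enumerate}
\item[(a)] If $[a,b]$ meets none of the intervals $[U_j-\Delta_j/2,U_j+\Delta_j/2]$, then $S$ has spread at most $C+C\int_a^bdx/\dist(x,\mathcal U)$.
\item[(b)] If $[a,b]=[U_j-\Delta_j,U_j+\Delta_j]$, then either $S$ has spread $O(1)$, or there is a continuous map $p:S\to[0,T_{n_j}]$ with
\[ \rho\log|z|=\rho s_j-\ell_j/4+\omega_{n_j}(p(z))+O(1). \]
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $S$ does not lie in an initial piece. In case (a), $S$ then lies in a single band, and the claim is \eqref{eq:koebe} for the inverse of $B_j+A_j\circ\zeta_j$.

For (b), the case $j=0$ is clear. Let $j\ge1$; we work in the plane of $\zeta=\zeta_j$ and omit the index $j$. The set $S$ consists of at most three connected parts, lying in the $j$-th band, the $j$-th layer and the $(j+1)$-th band. The first two have diameter $O(\Delta)$ in the coordinate $A$. The third has diameter $O(\Delta)$ in the coordinate $\tilde A=A_{j+1}\circ(\mu H)$.

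On $S\cap V$ we have $\re\zeta\ge\re A\ge X-2\Delta$. On $S\cap O$ we have $\re H\le2\Delta<\kappa X$, by Lemma \ref{lem:inner}(a). So by Lemma \ref{lem:outer}(b), each point of $S$ is within distance $r$ of the tentacle or of the line $\re\zeta=X$.

Suppose that $S$ comes within $r$ of a point $\zeta'$ of this line at distance at least $X$ from the mouth. By reflection, $A$ is univalent on a disc of radius $cX$ around $\zeta'$, with $1\le|A'(\zeta')|\le C$. Hence $\tau$ is univalent on a corresponding half-disc of radius $cX$, and by reflection on the full disc. In view of \eqref{eq:tau}, both $A$ and $\tilde A$ thus extend univalently to a disc of radius $cX$ around $\zeta'$, with derivatives bounded below. It follows that $S$ has diameter $O(\Delta)$. By Lemma \ref{lem:coord}, its spread is $O(1)$.

Otherwise each point of $S$ is within $r$ of the tentacle or within $2X$ of the mouth. Since $r/X=O(1/t)$ is much smaller than the gaps in the corridor, we can define a continuous map $p$ as follows. Collapse the neighborhoods of the mouth and the neck to the initial point of $\Pi$. Retract the neighborhood of the corridor to $\Pi$, and collapse the vertical segments of $\Pi$. The formula now follows from \eqref{eq:height}, Lemma \ref{lem:coord} and the definition of $t_j$.
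\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
By Proposition \ref{prop:growth}, $f$ has steady growth of order $\rho$. We check the remaining conditions of Theorem \ref{thm:crit}. Let $\gamma$ be a path in $K$. Then $\varphi^{-1}\circ\gamma$ lies in one tube, and its levels fill the interval $[a',b']+\log(1/\eps)$.

\smallskip\noindent\emph{Condition (b).}
Cut the interval of levels at the points $U_j\pm\Delta_j$, and apply Lemma \ref{lem:slow} to the pieces. The levels in $[U_j/2,2U_j]$ contribute at most
\[ C\ell_j+C\log(U_j/\Delta_j)=O(t_j^{1/5}) \]
to the spread. The sum over the relevant $j$ is $O(1+(\log^+b')^{1/4})$. The other levels contribute $O(1+\log(b'/a'))$.

\smallskip\noindent\emph{Condition (c).}
Let $b'-a'<\sqrt{b'}$, and let $b-a$ be large. Then $b'$ is large, by (b). If Lemma \ref{lem:slow}(a) applied, the levels would have distance at least $\sqrt{b'}$ from $\mathcal U$, and $b-a$ would be bounded. So the levels meet some $[U_j-\Delta_j/2,U_j+\Delta_j/2]$, and hence lie in $[U_j-\Delta_j,U_j+\Delta_j]$. Now (c) is the second alternative of Lemma \ref{lem:slow}(b).

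\smallskip\noindent\emph{Condition (d).}
Suppose that $\gamma$ spans a large index $i$. We claim that its tube passes through the $i$-th band, with $|\im A_i|\le2N_i$ there.

Take a subpath with range $[s_{i-1},s_i^{1/5}]$. By \eqref{eq:stretch}, it yields a point $z$ of the tube with $\log|z|\le s_i^{1/5}+O(1)$ and with level at least $\exp(cs_i^{1/5})$. This level is much larger than $U_{i-1}$ and $\mu_{i-1}$, and $z\notin\T_{i+1}$ by \eqref{eq:far}. So $z$ lies in the $i$-th band, and Lemma \ref{lem:coord} gives $|\zeta_i(z)|\le\exp(Cs_i^{1/5})$. The map $A_i$ extends univalently to $\{|\zeta|<X_i\}$, with $A_i(0)=0$ and $A_i'(0)\le1$. Hence $|A_i(\zeta_i(z))|\le N_i$, and the claim follows.

With $x_1,\dots,x_4$ from Lemma \ref{lem:inner}(b) for $V_j$, put
\[ I_j=[x_1,x_4]+B_j+\log\eps\subset[U_j-2N_j^3,U_j]. \]
Let $\gamma$ span $i=j^+$, and let $\beta$ be a subpath whose image crosses $I_i$. Along $\varphi^{-1}\circ\beta$, the function $\re A_i$ takes the four values belonging to $V_i$ in order or in reverse order. By the claim and Lemmas \ref{lem:inner}(b) and \ref{lem:coord}, the corresponding values of $\log|\beta|$ alternate between
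\[ U_j-\frac{\ell_i}{4\rho}+O(1)\qquad\text{and}\qquad U_j+\frac{\ell_i}{4\rho}+O(1). \]
Now $\log\ell_i\asymp(\log U_j)^{1/3}\asymp t_j^{1/3}$, whereas $\log N_j=t_j^{1/4}$. So for large $j$ the interval $I_j$ lies between these values, and $\beta$ crosses it three times.

Theorem \ref{thm:crit} therefore applies, and the proof is complete.
\end{proof}

\appendix
\section{Some Function-Theoretic Facts}

The first statement is a consequence of Beurling's projection theorem \cite[Section III.9]{GM}. The second is the theorem of Teichm\"uller, Wittich and Belinskii \cite[Section V.6]{LV}.

\begin{thm}[Beurling's Estimate]\label{thm:beurling}
Let $v\ge0$ be continuous and subharmonic on $\{|z|<r\}$, and suppose that $v$ has a zero on each circle $|z|=r'<r$. Then $v(z)\le C(|z|/r)^{1/2}\sup v$, where $C$ is absolute.
\end{thm}

\begin{thm}[Conformality at Infinity]\label{thm:twb}
Let $\varphi:\C\to\C$ be quasiconformal, and suppose that its complex dilatation $\mu$ satisfies $\iint_{|z|>1}|\mu(z)|\,|z|^{-2}\,dx\,dy<\infty$. Then $\varphi(z)/z$ has a finite nonzero limit at $\infty$.
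\end{thm}

\begin{lem}[Interpolation]\label{lem:interp}
Let $q\ge10$ be an integer and $N\ge1000q$. Let $\tau$ be univalent on $\{|\re w|<N\}$ and map $i\R$ onto itself, with $100\le\tau'\le2^{q-3}$ there. Then there is a quasiregular map $\mathcal E$ on $\{0\le\re w\le2q\}$, with dilatation bounded by an absolute constant, such that the following hold.
\begin{enumerate}
\item[(a)] $\mathcal E(w)=e^w$ for $\re w=0$, and $\mathcal E(w)=e^{q+\tau(w)}$ for $\re w=2q$.
\item[(b)] $\log|\mathcal E|\le q+\re\tau$.
\item[(c)] The preimage of $(-\infty,0]$ cuts the strip into parts of diameter $O(q)$, on each of which $\mathcal E$ is injective. Each part ends in one arc of the right boundary, along which $\arg\mathcal E$ increases by $2\pi$. It begins either with one such arc of the left boundary, or with an \emph{initial piece} of diameter $O(1)$ that is mapped onto a slit disc $\{|z|<e^k\}\setminus(-\infty,0]$, where $2\le k\le q$. Outside the closures of the initial pieces, $|\mathcal E|\ge1$.
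\end{enumerate}
\end{lem}
\begin{proof}
We use two model maps of the unit square $\{0\le x,y\le1\}$. The first is $-e^{x+2\pi iy}$. The second agrees with it on the left, top and bottom sides, and equals $-e^{1+4\pi iy}$ on the right side.

To obtain the second model, take the annulus $\{1\le|z|\le e\}$ cut along $[-e,-1]$, and the disc $\{|z|\le e\}$ cut along $[-e,-2]$. Glue the upper edge of the first cut to the lower edge of the second along $[-e,-2]$. The result is a closed topological disc with piecewise smooth boundary and nonzero angles. So it has a bi-Lipschitz parametrization by the square with the required boundary values. The second model is this parametrization followed by the projection to the plane.

Put $\eta(y)=\im\tau(iy)$. By Koebe's theorem, $|\tau''/\tau'|\le8/N$ for $|\re w|\le N/2$. The points where $\eta$ is an odd multiple of $\pi$ divide $\R$ into \emph{edges}. For each odd multiple of $\pi$, choose a nearest endpoint of an edge; these points define a partition $\mathcal Z_1$ of $\R$. Each of its intervals consists of $m\le2^{q-2}$ edges, where $m\asymp\eta'$.

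Obtain $\mathcal Z_{k+1}$ from $\mathcal Z_k$ by splitting each interval with $m\ge2$ edges into intervals with $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$ edges. Then $\mathcal Z_q$ is the partition into edges. The interval of $\mathcal Z_k$ at $y$ has length comparable to
\[ \lambda_k(y)=\max(2^{-k},1/\eta'(y)). \]
Put $\xi_1=1$ and $\xi_{k+1}=\xi_k+\lambda_k$. The functions $\xi_1<\dots<\xi_q\le q$ are $1$-Lipschitz.

On the graph $\re w=\xi_k(\im w)$, let $|\mathcal E|=e^k$. Let $\arg\mathcal E$ increase from $-\pi$ to $\pi$ over each interval of $\mathcal Z_k$, affinely in $\eta$. The region between the $k$-th and $(k+1)$-th graphs over such an interval is, after scaling, uniformly bi-Lipschitz to the square. We fill it with the first model if the interval is not split. If it is split, we use the second model, after a piecewise linear adjustment that moves the splitting point to the midpoint of the right side. These maps agree along common horizontal sides.

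On $0\le\re w\le1$, let $|\mathcal E|=e^{\re w}$ and interpolate the argument linearly. To the right of the last graph, put $\mathcal E=\exp(q+\tau\circ\chi)$, where $\chi$ maps each horizontal segment $[\xi_q(y),2q]+iy$ affinely onto $[0,2q]+iy$.

The dilatation is uniformly bounded and (a) holds. On this strip $\arg\tau'$ is close to $0$. So $\re\tau$ increases along horizontal lines, which gives (b), and the curves on which $\im\tau$ is constant are nearly horizontal. Property (c) is now read off from the two models: the initial pieces are the slit discs in the copies of the second model.
\end{proof}

\end{document}
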